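# Nonlinear Landau damping of the Maxwellian in $\mathbb R^3$ with Coulomb interaction: the spherically symmetric case

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the unscreened Vlasov–Poisson system in $\mathbb R^3$ near the Maxwellian, or near a general positive, radially decreasing equilibrium. For bounded, spherically symmetric data of small relative entropy, we prove that the electric field tends to zero and that the distribution converges strongly to the equilibrium on bounded regions of space. No regularity or neutrality is assumed. For data of arbitrarily large entropy, the field relaxes to the set of steady fields.

## 1. Introduction

We study

$$\partial_tF+v\cdot\nabla_xF+E\cdot\nabla_vF=0,\qquad E=-\nabla\phi,\qquad -\Delta\phi=\rho:=\int_{\mathbb R^3}F\,dv-1 \tag{1.1}$$

on $\mathbb R^3_x\times\mathbb R^3_v$, near a homogeneous equilibrium $\mu(v)$. The nonlinear Landau damping problem asks whether $E(t)\to0$.

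### Previous results

On the torus, Mouhot and Villani [MV] proved damping for analytic and Gevrey data. It fails there at low regularity, because of small BGK waves [LZ].

In the whole space with a *screened* interaction, damping was proved by Bedrossian, Masmoudi and Mouhot [BMM1]. Han-Kwan, Nguyen and Rousset [HNR1] gave a Lagrangian proof for essentially Lipschitz data, which was sharpened in [HNX].

For the Coulomb interaction, the Penrose condition degenerates at low frequency. The linearized field then contains very weakly damped plasma oscillations [GS, BMM2, HNR2]. To my knowledge, nonlinear damping is known only for the Poisson equilibrium, which in dimension three is $c(1+|v|^2)^{-2}$ and whose heavy tail damps these oscillations. This is due to Ionescu, Pausader, Wang and Widmayer [IPWW]. Nguyen, Wei and Zhang [NWZ] gave another proof, and Ionescu and Nguyen [IN] treated dimension two. These results concern small, smooth, localized perturbations.

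The Maxwellian case is a well-known open problem; see for instance the introduction of [WXX]. I know of no earlier damping theorem for it, even for smooth spherically symmetric data. We settle the spherically symmetric case.

### Setting

Let $\mu(v)=m(|v|^2/2)$ with $\int\mu\,dv=1$. We assume that $m\in C^1(\mathbb R)$ maps $\mathbb R$ onto $(0,\infty)$, that $m'<0$, and that $m'$ is bounded on $[0,\infty)$. The values of $m$ on $(-\infty,0)$ are an auxiliary extension. This covers the Maxwellian, Fermi–Dirac, kappa and Poisson equilibria.

Put $m^{-1}(0)=+\infty$ and define the relative entropy

$$\mathfrak h(f,e)=\int_{m(e)}^f\big(e-m^{-1}(s)\big)\,ds,\qquad \mathcal H(F)=\iint\mathfrak h\big(F,\tfrac12|v|^2\big)\,dx\,dv+\frac12\int|E|^2dx .$$

The function $\mathfrak h$ is nonnegative and convex in $f$. For the Maxwellian it is $F\log(F/\mu)-F+\mu$.

We call $F$ spherically symmetric if $F(Ox,Ov)=F(x,v)$ for all rotations $O$. Then, with $r=|x|$,

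$$E=\mathcal E(r)\frac xr,\qquad \mathcal E(r)=r^{-2}\int_0^r\rho(s)s^2\,ds,\qquad\phi(r)=\int_r^\infty\mathcal E(s)\,ds .$$

For $A\ge m(0)$ and $M>0$, let $\mathcal S(A,M)$ be the set of weakly-$*$ continuous, spherically symmetric distributional solutions $F:[0,\infty)\to L^\infty(\mathbb R^6)$ of (1.1) such that

$$0\le F(t)\le A\quad\text{and}\quad\mathcal H(F(t))\le M\qquad\text{for all }t\ge0 .$$

**Proposition 0.** Every spherically symmetric $F_0$ with $0\le F_0\le A$ and $\mathcal H(F_0)\le M$ is the initial value of some $F\in\mathcal S(A,M)$.

The theorems apply to every solution in this class, so uniqueness is not needed. Some conclusions use the additional condition

$$F(0,x,v)\le g_0(|v|),\qquad g_0\text{ nonincreasing},\qquad \int_{\mathbb R^3}g_0(|v|)\,dv<\infty. \tag{D}$$

### Results

**Theorem 1 (Landau damping).** For every $A\ge m(0)$ there is $\varepsilon=\varepsilon(A,m)>0$ such that every $F\in\mathcal S(A,\varepsilon)$ has the following properties.

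- **(a)** $\|\phi(t)\|_{L^\infty}+\|E(t)\|_{L^p}\to0$ as $t\to\infty$, for $2<p<15/4$.
- **(b)** $\int_{|x|\le a}\int_{\mathbb R^3}|F(t)-\mu|\,dv\,dx\to0$ for every $a>0$.
- **(c)** For every $\delta>0$, the measure of $\{t:\|E(t)\|_{L^3}>\delta\}$ is bounded by a constant depending only on $\delta,A,m$.
- **(d)** If (D) holds, then $\|E(t)\|_{L^p}\to0$ for all $2<p\le\infty$. Moreover, the particle velocities $V(t,\cdot)$ converge locally in measure.

For example, the whole theorem applies to $F_0=\mu\,(1+\delta g)$, where $\mu$ is the Maxwellian, $\delta$ is small, and $g$ is any bounded spherically symmetric function with compact support in $x$.

For a radial potential $\phi_*$, put $H_*(x,v)=\frac12|v|^2+\phi_*(x)$ and define the open *escaping region*

$$U=\Big\{(x,v):\ x\ne0,\ \ H_*(x,v)>\sup_{r'\ge|x|}\Big(\phi_*(r')+\frac{|x\wedge v|^2}{2r'^2}\Big)\Big\}.$$

**Theorem 2 (large data).** Let $M$ be arbitrary, $F\in\mathcal S(A,M)$, and $t_n\to\infty$. There are a subsequence and a time-independent $F_*\in\mathcal S(A,M)$, with field $E_*=-\nabla\phi_*$, such that:

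- $E(t_n+t)\to E_*$ in $L^p$, locally uniformly in $t$, for $2<p<15/4$. If (D) holds, this is true for $2<p\le\infty$.
- $F_*=m(H_*)$ on $U$, and $F(t_n)\to F_*$ in $L^1_{\rm loc}(U)$.

In particular $\|E(t+s)-E(t)\|_{L^3}\to0$ for every $s$. Thus plasma oscillations die out whatever their initial size.

**What is not proved.** Spherical symmetry is essential to the proof, and the problem without symmetry remains open. Unlike [IPWW], we obtain no pointwise decay rate and no scattering of positions. We also do not decide whether nonzero steady fields exist at large entropy.

No decay rate can hold uniformly on $\mathcal S(A,\varepsilon)$. Indeed, take $F(T-t,x,-v)$ on $[0,T]$ and continue it by Proposition 0. This solution has the field $E(0)$ at the arbitrarily late time $T$.

### Method

Like [HNR1], we use a Lagrangian viewpoint. One reads $F-\mu$ off the change of $\mu(V)$ along characteristics, compares characteristics with straight lines, and uses dispersion in physical space instead of regularity. In [HNR1] the comparison rests on fast time decay of $E$, which fails here. We use a dispersive estimate for narrow beams that needs no time decay at all (§3).

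It follows that beams carry entropy irreversibly to infinity (§4). A field that kept oscillating would keep giving entropy to fast beams, so every limiting field is static (§5). Finally, small static fields vanish (§7).

We borrow several classical ideas:

- the energy–Casimir functional (see [R]);
- Bony's interaction functional [B], a one-dimensional relative of Serre's compensated integrability [S];
- the high-velocity limit from inverse scattering [EW];
- the scheme "compactness plus a Liouville theorem" from dispersive equations [MM].

Unless stated otherwise, implicit constants depend only on $m,A,M$.

## 2. Consequences of the entropy bound

Write $e=|v|^2/2$, $m_A=\min(m,A)$, and $\eta(x)=\int\mathfrak h(F,e)\,dv$. Thus $\int\eta\,dx\le M$. Define the *energy mismatch*

$$h=e-m^{-1}(F)\in[-\infty,\infty).$$

Since $|m'|$ is bounded above on $[m^{-1}(A),\infty)$ and bounded below on compact sets,

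$$\mathfrak h\gtrsim(F-\mu)^2,\qquad\qquad \mathfrak h\ge c_N\min(|h|,1)^2\quad\text{for }|v|\le N. \tag{2.1}$$

We have $|e-m^{-1}(s)|\ge\lambda$ when $s\notin[m(e+\lambda),m(e-\lambda)]$. Hence, for every $\lambda>0$,

$$\lambda|F-\mu|\le\mathfrak h+\lambda\big(m_A(e-\lambda)-m_A(e+\lambda)\big).$$

Taking $\lambda=1+|v|$ gives

$$(1+|v|)|F-\mu|\le\mathfrak h+\omega(v),\qquad\omega\in L^1(\mathbb R^3). \tag{2.2}$$

Indeed, regard $\mu$ as a function of $u=|v|$. For $u\ge3$ we have $\omega\le(1+u)\big(\mu(u-2)-\mu(u+2)\big)$. Shifting $u$ in the two terms shows that $\int\omega\lesssim1+\int\mu$.

Next,

$$\frac d{ds}\int m_A\big(\tfrac12|v|^2-s\big)\,dv=2\pi\sqrt2\int_0^\infty m_A(e-s)\,e^{-1/2}de\lesssim(1+|s|)^{1/2}.$$

A constant $\lambda$ therefore gives $|\rho|\lesssim\eta/\lambda+\lambda+\lambda^{3/2}$. Optimizing yields $|\rho|\lesssim\eta^{1/2}+\eta^{3/5}$, so $\rho(t)$ is bounded in $L^2+L^{5/3}$. It follows that

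$$\|r\mathcal E\|_{L^2(dr)}\lesssim1,\qquad|\mathcal E(r)|\lesssim\min(r^{-4/5},r^{-1}),\qquad|\phi(r)|\lesssim(1+r)^{-1/2}. \tag{2.3}$$

The first bound is the field energy. For $r\le1$, the second follows from Hölder's inequality. For $r\ge1$, it follows because $r\mathcal E$ and $(r\mathcal E)'=r\rho-\mathcal E$ are uniformly bounded in $L^1$ on unit intervals. The third follows from the first two.

**Compactness.** Test (1.1) with a radial cutoff in $v/R$ and let $R\to\infty$. By (2.2) and (2.3) we get $\partial_t\rho+\operatorname{div}j=0$, where $j=\int v(F-\mu)\,dv$ is bounded in $L^\infty_tL^1_{\rm loc}$. So $\int q(r)r^2\mathcal E(t,r)\,dr$ is uniformly Lipschitz in $t$ for each $q\in C_c^\infty(0,\infty)$. Also, $\mathcal E(t,\cdot)$ is bounded in $W^{1,5/3}_{\rm loc}(0,\infty)$. Hence the fields are equicontinuous in $(t,r)$, locally in $r>0$.

By (2.3) and the Arzelà–Ascoli theorem, any sequence of time translates of such fields has a convergent subsequence. Locally uniformly in $t$, the fields converge uniformly on each set $\{r\ge r_0>0\}$ and in $L^p$ for $2<p<15/4$, and the potentials converge uniformly.

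**Characteristics.** We use the following theorem of DiPerna and Lions [DL1]; see also [AC].

*Let $\mathbf b$ be divergence free, with $\mathbf b\in L^1_tW^{1,1}_{\rm loc}$ and $\mathbf b/(1+|z|)\in L^1_tL^1+L^1_tL^\infty$ on bounded time intervals. Then $\mathbf b$ has a measure-preserving flow $Z(t,z)$ whose trajectories are absolutely continuous integral curves for a.e. $z$. Every bounded, weakly continuous solution of the transport equation satisfies $F(t,Z(t,z))=F(0,z)$ a.e., for each $t$.*

The theorem applies to $\mathbf b=(v,E)$. Indeed $|\nabla E|\lesssim|\rho|+|\mathcal E|/r$ is locally integrable, and

$$\iint_{|E|>1+|v|}\frac{|E|}{1+|v|}\,dx\,dv\lesssim\int_{|E|>1}|E|^3dx\lesssim1 .$$

We write $Z=(X,V)$ and call $z$ the *label* of a particle. Along a trajectory, $L=|X\wedge V|$ is constant and $h=\frac12|V|^2-m^{-1}(F(0,z))$.

## 3. A dispersive estimate for beams

Call a pair $(s,z)$ *outgoing* if $X(s,z)\cdot V(s,z)\ge0$, and *incoming* otherwise. Let $I(s,z)=[s,\infty)$ in the first case and $I(s,z)=[0,s]$ in the second. Define the *impulse*

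$$K(s,z)=\int_{I(s,z)}|E(t,X(t,z))|\,dt .$$

Let $(x,v)=Z(s,z)$ and $t\in I(s,z)$. Then $|x+(t-s)v|\ge(|x|+|v||t-s|)/\sqrt2$. Therefore, as long as the impulse received between $s$ and $t$ is at most $|v|/8$,

$$|V(t)-v|\le|v|/8,\qquad|X(t)|\ge\tfrac12\big(|x|+|v||t-s|\big). \tag{3.1}$$

For $a,R,\Lambda>0$ set

$$\Gamma(a,R,\Lambda)=\{(x,v):\ |x|\ge a,\ \ R\le|v|\le2R,\ \ |x\wedge v|\le\Lambda R\}.$$

**Lemma 3.** Let $s\ge0$ and $k=\min(K(s,\cdot),R/8)$. Let $B$ be a set of labels of finite measure with $Z(s,B)\subset\Gamma(a,R,\Lambda)$. Then

$$\int_Bk\,dz\lesssim\Lambda^{2/3}a^{-1/6}|B|^{2/3},\qquad\int_Bk^2dz\lesssim\Lambda^{4/3}a^{-1/3}|B|^{1/3}. \tag{3.2}$$

Moreover,

$$\big|\{z:\ Z(s,z)\in\Gamma(a,R,\Lambda),\ K(s,z)\ge R/8\}\big|\lesssim\Lambda^2a^{-1/2}R^{-3}. \tag{3.3}$$

*Proof.* We treat outgoing pairs. Incoming pairs are treated identically, backward in time.

Stop each trajectory at the time $\tau(z)\le\infty$ when its impulse since time $s$ reaches $R/8$. Put $r=|X|$ and $w=\dot r$. On $[s,\tau)$ we have

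$$r\ge\tfrac12\big(a+R(t-s)\big),\qquad|w|\le3R,\qquad\dot w=\mathcal E+L^2/r^3\ge-|\mathcal E| .$$

Since $w$ is bounded and the negative part of $\dot w$ has integral at most $R/8$, we get $\int_s^\tau|\dot w|\,dt\lesssim R$.

Push forward Lebesgue measure on $\{z\in B:\tau(z)>t\}$ by $z\mapsto(r,w)$, and let $g(t,r,w)$ be its density. Put $\nu=\int g\,dw$. After integrating out angles, $dx\,dv=8\pi^2L\,dL\,dr\,dw$. The flow preserves volume and $L$, so

$$0\le g\le G:=4\pi^2\Lambda^2R^2,\qquad\int\nu\,dr\le|B| .$$

For two labels $z,z'\in B$, put $\xi(t)=r(t,z)-r(t,z')$ on $[s,\min(\tau(z),\tau(z')))$. Let $\sigma_\delta$ be the odd primitive of $(2\delta)^{-1}\mathbf 1_{(-\delta,\delta)}$. Integration by parts gives

$$\frac1{2\delta}\int\mathbf 1_{|\xi|<\delta}\,\dot\xi^2\,dt=\int\dot\xi\,\frac d{dt}\sigma_\delta(\xi)\,dt\le\sup|\dot\xi|+\int|\ddot\xi|\,dt\lesssim R .$$

Integrate over $B\times B$ and let $\delta\to0$. For fixed $t$, the $w$-moments of $g$ lie in $L^2(dr)$, so the limit exists. Fatou's lemma in $t$ then gives

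$$\int_s^\infty\!\!\iiint(w-w')^2g(t,r,w)\,g(t,r,w')\,dw\,dw'\,dr\,dt\lesssim R|B|^2 .$$

Since $g\le G$, we have $\int(w-w')^2g\,dw\ge\nu^3/(12G^2)$ for every $w'$. Hence

$$\int_s^\infty\|\nu(t)\|_{L^4(dr)}^4\,dt\lesssim\Lambda^4R^5|B|^2 .$$

Now use $\|r\mathcal E\|_{L^2(dr)}\lesssim1$, the interpolation $\|\nu\|_2\le|B|^{1/3}\|\nu\|_4^{2/3}$, and Hölder's inequality in $t$:

$$\begin{aligned}\int_Bk\,dz&=\iint|\mathcal E|\,\nu\,dr\,dt\lesssim|B|^{1/3}\int_s^\infty\frac{\|\nu(t)\|_4^{2/3}}{a+R(t-s)}\,dt\\&\lesssim|B|^{1/3}\big(\Lambda^4R^5|B|^2\big)^{1/6}\big(a^{-1/5}R^{-1}\big)^{5/6}.\end{aligned}$$

This is the first bound in (3.2). Applying it to subsets of $\{k\ge\lambda\}$ gives

$$|\{z:Z(s,z)\in\Gamma(a,R,\Lambda),\ k\ge\lambda\}|\lesssim\Lambda^2a^{-1/2}\lambda^{-3},$$

which contains (3.3). The second bound in (3.2) follows by integrating $2\lambda\min(|B|,C\Lambda^2a^{-1/2}\lambda^{-3})$ over $\lambda>0$. ∎

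## 4. Entropy carried to infinity

Call $(s,z)$ *free* if $K(s,z)<|V(s,z)|/8$. For a free outgoing pair, $V(t,z)$ converges as $t\to\infty$, and we let $\bar h(s,z)$ be the limit of $h$ along the trajectory. For a free incoming pair, we let $\bar h(s,z)$ be the value of $h$ on the trajectory at time $0$.

For $N\in\mathbb N$ put $\Omega_N=\{|x|\le N,\ 1/N\le|v|\le N\}$ and

$$d_N(s)=\int_{\{z:\ (s,z)\text{ free},\ Z(s,z)\in\Omega_N\}}\min(|\bar h(s,z)|,1)^2\,dz .$$

Set $d_N(s)=0$ for $s<0$.

**Lemma 4.** $\int_0^\infty d_N(s)\,ds\le C_N$, uniformly on $\mathcal S(A,M)$.

*Proof.* Fix $z$. By (3.1), the times $s$ at which $(s,z)$ is free and outgoing with $Z(s,z)\in\Omega_N$ form a set of diameter at most $2N^2$. If this set is nonempty, then $\lim_{t\to\infty}|V(t,z)|<2N$. By Fubini's theorem, Fatou's lemma and volume preservation, the outgoing pairs contribute at most

$$2N^2\sup_{t\ge0}\iint_{|v|\le2N}\min(|h(t)|,1)^2\,dx\,dv .$$

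This is bounded by (2.1). The incoming pairs are bounded in the same way, using time $0$. ∎

Call a sequence $(F_n,t_n)$, with $F_n\in\mathcal S(A,M)$, *quiet* if $t_n\to\infty$ and

$$\int_{t_n-N}^{t_n+N}d_N^{F_n}(s)\,ds\to0\qquad\text{for every }N .$$

By Lemma 4, for a fixed solution $F$, every sequence $(F,t_n)$ with $t_n\to\infty$ is quiet. Since $d_N$ increases with $N$, a fixed shift of the times $t_n$ preserves quietness.

Along a quiet sequence we translate time. Thus $F_n(t),E_n(t),Z_n(t),h_n(t)$ denote the quantities at time $t_n+t$.

**Lemma 5.** Consider a quiet sequence and fix $a,R,\Lambda$. Let $\Sigma_n$ be measurable sets of pairs $(t,z)$ on which $Z_n(t,z)\in\Gamma(a,R,\Lambda)$ and $|t|+|X_n(t,z)|$ is bounded independently of $n$. Let $\Sigma_{n,t}$ be their time slices. Then

$$\iint_{\Sigma_n}\min\big(|h_n(t,Z_n)|,R^2\big)^2\,dz\,dt\lesssim R^2\Lambda^{4/3}a^{-1/3}\int|\Sigma_{n,t}|^{1/3}dt+o(1)$$

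as $n\to\infty$.

*Proof.* If $K\ge R/8$, then $\min(|h|,R^2)\le8Rk$. Otherwise the pair is free and $|h-\bar h|\le3Rk$. In both cases

$$\min(|h|,R^2)\le8Rk+\max(1,R^2)\,\mathbf 1_{\rm free}\min(|\bar h|,1).$$

Use (3.2) for the first term and quietness for the second. ∎

The constant $c_N$ in (2.1) is exponentially small for the Maxwellian. It affects only the term $o(1)$, which is why we can later let $R\to\infty$.

## 5. Limiting fields are static

**Proposition 6.** Let $(F_n,t_n)$ be quiet and let $E_n\to E_*$ as in §2. Then $E_*$ does not depend on $t$.

*Proof.* Fix $\chi\in C_c^\infty(\mathbb R)$ and $Y\in C_c^\infty(1/\Lambda,\Lambda)$, where $\Lambda>1$. In this proof, constants may also depend on $\chi,Y,\Lambda$, but not on $R$.

Choose $\alpha\in C_c^\infty(1,2)$ with $\int\alpha(|v|)\,dv=1$, and $\theta\in C_c^\infty(-2,2)$ with $\theta=1$ on $[-1,1]$. Put

$$u=|v|,\qquad y=\frac{x\cdot v}u,\qquad b=\frac{|x\wedge v|}u,\qquad\text{so that}\quad r^2=b^2+y^2 .$$

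For $R\ge2\Lambda$ and $D=R^6$ define

$$\psi(t,x,v)=\chi\Big(t-\frac yu\Big)\frac{Y'(b)}b\,\alpha\Big(\frac uR\Big)\,\theta\Big(\frac yD\Big),\qquad J_R=\iiint E_*\cdot v\,\psi\,dx\,dv\,dt .$$

The function $\psi$ is smooth and compactly supported away from $x=0$.

*Step 1: $|J_R|\lesssim R^{8/3}$.*

Let $\beta_n$ be the truncation of $h_n$ to $[-R^2,R^2]$. Along trajectories, $\dot\beta_n=\mathbf 1_{|h_n|<R^2}\,E_n\cdot V$ a.e. Integrate $\frac d{dt}(\beta_n\psi)$ over times and labels. For large $n$ this gives

$$\iiint E_n\cdot v\,\psi=\iiint\mathbf 1_{|h_n|\ge R^2}\,E_n\cdot v\,\psi-\iiint\beta_n\,(\partial_t+v\cdot\nabla_x+E_n\cdot\nabla_v)\psi .$$

The first three factors of $\psi$ are invariant under free transport. Hence

$$|(\partial_t+v\cdot\nabla_x)\psi|\lesssim\frac RD\,\mathbf 1_{D\le|y|\le2D}.$$

Because $E_n$ is parallel to $x$, we have $E_n\cdot\nabla_vb=-b\,E_n\cdot v/u^2$. Also $|\nabla_vy|=b/u$ and $|\nabla_v(y/u)|\lesssim r/u^2$. Thus

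$$|E_n\cdot\nabla_v\psi|\lesssim\frac{|E_n|}R\Big(1+\frac rR\Big).$$

Finally, $\mathbf 1_{|h_n|\ge R^2}\le|\beta_n|/R^2$. Together these give

$$\Big|\iiint E_n\cdot v\,\psi\Big|\lesssim\iiint_{\operatorname{supp}\psi}|\beta_n|\Big[\frac{|E_n|}R\Big(1+\frac rR\Big)+\frac RD\,\mathbf 1_{r\ge D}\Big]. \tag{5.1}$$

Split $\operatorname{supp}\psi$ into the pieces $\Sigma^a$ on which $a\le r\le2a$, where $a=2^i/\Lambda\lesssim D$ and $i\ge0$. On $\Sigma^a$ we have $(x,v)\in\Gamma(a,R,2\Lambda)$ and $|t|\lesssim1+a/R$.

For fixed $(t,v)$, the point $x$ satisfies $b\le\Lambda$, $|y|\le2a$ and $|y-ut|\lesssim R$. So

$$|\Sigma^a_t|\lesssim R^3\min(a,R),\qquad|\Sigma^a|\lesssim R^3a .$$

Lemma 5 and volume preservation now give

$$\limsup_n\|\beta_n\|_{L^2(\Sigma^a)}^2\lesssim R^2a^{-1/3}\Big(1+\frac aR\Big)R\min(a,R)^{1/3}\lesssim R^3\Big(1+\frac aR\Big)^{2/3}. \tag{5.2}$$

For fixed $(t,x)$, the directions $v/u$ occurring in $\Sigma^a$ fill a solid angle $\lesssim a^{-2}$. If $a\ge R$, then $|y|\ge a/2$. In that case, for each direction, the condition $|t-y/u|\lesssim1$ confines $u$ to a set of length $\lesssim R^2/a$. So for every $a$, the $v$-sections of $\Sigma^a$ have measure $\lesssim R^3a^{-2}(1+a/R)^{-1}$. Since $\|E_n(t)\|_2\lesssim1$,

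$$\|E_n\|^2_{L^2(\Sigma^a)}\lesssim R^3a^{-2}. \tag{5.3}$$

Apply the Cauchy–Schwarz inequality in (5.1), use (5.2) and (5.3), and let $n\to\infty$:

$$\begin{aligned}|J_R|&\lesssim R^2\sum_{a\lesssim D}\frac1a\Big(1+\frac aR\Big)^{4/3}+\frac RD\,(R^3D)^{1/2}R^{3/2}\Big(\frac DR\Big)^{1/3}\\&\lesssim R^2+R^{2/3}D^{1/3}+R^{11/3}D^{-1/6}\ \lesssim\ R^{8/3}.\end{aligned}$$

*Step 2: the limit of $R^{-3}J_R$.*

With $r=\sqrt{b^2+y^2}$, define

$$P(t,y)=\int\phi_*(t,r)\,Y'(b)\,db=\int Y(b)\,\frac br\,\mathcal E_*(t,r)\,db .$$

By (2.3), $|P|\lesssim(1+|y|)^{-2}$. For fixed $v$, use cylindrical coordinates $dx=2\pi b\,db\,dy$, in which $E_*\cdot v=-u\,\partial_y\phi_*$. Integrating by parts in $y$,

$$J_R=2\pi\int\alpha\Big(\frac uR\Big)\iint P\,\Big[-\chi'\Big(t-\frac yu\Big)\theta\Big(\frac yD\Big)+\frac uD\,\chi\Big(t-\frac yu\Big)\theta'\Big(\frac yD\Big)\Big]\,dy\,dt\,dv .$$

The bracket differs from $-\chi'(t)$ by $O(\min(1,|y|/R))$ in $L^1_t$. Therefore

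$$R^{-3}J_R\to-2\pi\iint\chi'(t)P(t,y)\,dy\,dt\qquad\text{as }R\to\infty .$$

By Step 1, this limit is zero.

*Step 3: inversion.*

Put $\bar{\mathcal E}(r)=\int\chi'(t)\mathcal E_*(t,r)\,dt$. This function is continuous, is $O(1/r)$, and is integrable at infinity. Since $Y$ is arbitrary, Step 2 shows that

$$\int_{\mathbb R}\frac{\bar{\mathcal E}\big(\sqrt{b^2+y^2}\big)}{\sqrt{b^2+y^2}}\,dy=0\qquad\text{for all }b>0 .$$

Take $b=\sqrt{a^2+y'^2}$ and integrate over $y'\in\mathbb R$. Polar coordinates in $(y,y')$ give $2\pi\int_a^\infty\bar{\mathcal E}\,dr=0$ for all $a>0$. So $\bar{\mathcal E}=0$. Since $\chi$ is arbitrary, $\partial_tE_*=0$. ∎

## 6. The limiting steady state

**Proposition 7.** In the setting of Proposition 6, $F_n(s)\to m(H_*)$ in $L^1_{\rm loc}(U)$ for every $s$. Moreover, $E_*$ is the field of a time-independent $F_*\in\mathcal S(A,M)$ with $F_*=m(H_*)$ on $U$.

*Proof.* We may take $s=0$. The radial velocity $w$ does not vanish on $U$. Let $Q\subset U\cap\{w>0\}$ be compact; for $w<0$ we argue backward in time. There is $c>0$ such that

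$$2H_*(x,v)-2\phi_*(r')-L^2/r'^2\ge4c^2\qquad\text{for }(x,v)\in Q,\ r'\ge|x| . \tag{6.1}$$

Fix $T\ge1$, and follow the trajectories with $Z_n(0,z)\in Q$ for $0\le t\le T+1$. As long as $w\ge0$, they stay in a compact subset of $\{x\ne0\}$ that is independent of $n$. There,

$$\tfrac d{dt}H_*(Z_n)=(E_n-E_*)\cdot V_n=o(1).$$

Since $w^2=2H_*(Z_n)-2\phi_*(r)-L^2/r^2$, inequality (6.1) and continuity show that $w\ge c$ on all of $[0,T+1]$ for large $n$.

For $t\in[T,T+1]$ we thus have $|X_n|\ge cT$, $c\le|V_n|\le C_Q$ and $L\le C_Q$. By (2.3), also

$$h_n(t,Z_n(t,z))=\big(H_*-m^{-1}(F_n(0))\big)(Z_n(0,z))+O_Q(T^{-1/2})+o(1).$$

Apply Lemma 5 with $a=cT$ to finitely many dyadic ranges of speed. We obtain

$$\limsup_n\iint_Q\min\big(|H_*-m^{-1}(F_n(0))|,1\big)^2dx\,dv\le C_QT^{-1/3}.$$

Let $T\to\infty$. Then $F_n(0)\to m(H_*)$ in measure on $Q$, and hence in $L^1(Q)$.

For the second claim, let $F_\infty$ be a weak-$*$ limit point of $F_n$ in $(t,x,v)$. It solves the Vlasov equation with field $E_*$. Let $F_*$ be a weak-$*$ limit point of $T^{-1}\int_0^TF_\infty\,dt$ as $T\to\infty$. It is a stationary solution in the field $E_*$, and it equals $m(H_*)$ on $U$.

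By (2.2), velocity tails are uniformly small in both limits, so $\operatorname{div}E_*=\int F_*\,dv-1$. Convexity and lower semicontinuity give $\mathcal H(F_*)\le M$. ∎

## 7. Small steady fields vanish

**Proposition 8.** There is $\varepsilon=\varepsilon(A,m)>0$ with the following property. Suppose $F_*$ is spherically symmetric, $0\le F_*\le A$, $\mathcal H(F_*)\le\varepsilon$, and $F_*=m(H_*)$ a.e. on $U$. Then $\phi_*=0$.

*Proof.* We drop the stars and take $\varepsilon\le1$, so that constants depend only on $A$ and $m$. Put $\Phi(r)=\sup_{r'\ge r}|\phi(r')|\lesssim1$. Write $|v|^2=w^2+v_\perp^2$, where $v_\perp=L/r$.

*Step 1: $\phi\in H^1$.* If $w^2>4\Phi(r)$, then $(x,v)\in U$, and there $h=-\phi(x)$. This condition holds on a set of bounded velocities whose measure is bounded below independently of $x$. By (2.1), $\eta(x)\gtrsim\phi(x)^2$. Hence

$$S:=\|\phi\|_{H^1(\mathbb R^3)}\lesssim\varepsilon^{1/2}.$$

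The inequality $r^2\phi(r)^2\le2\int_r^\infty s^2|\phi\phi'|\,ds$ then gives $r\Phi(r)\lesssim S$.

*Step 2: the volume of trapped velocities.* Let $\mathcal T(x)=\{v:(x,v)\notin U\}$, and let $v\in\mathcal T(x)$ with $w\ne0$. Then $w^2\le4\Phi(r)$, and for some $r'>r$,

$$\frac{v_\perp^2}2\Big(1-\frac{r^2}{r'^2}\Big)\le\phi(r')-\phi(r).$$

If $r'\ge2r$, this gives $v_\perp^2\lesssim\Phi(r)$. If $r'<2r$, it gives

$$v_\perp^2\le\frac4{r'-r}\int_r^{r'}|s\mathcal E(s)|\,ds .$$

Put $q=\Phi+\mathcal M(s\mathcal E)$, where $\mathcal M$ is the one-dimensional Hardy–Littlewood maximal operator. We have shown that $|\mathcal T(x)|\lesssim\Phi(r)^{1/2}q(r)$.

Since $\Phi(r)\le\int_r^\infty|\mathcal E|$, Hardy's inequality and the maximal theorem give $\|q\|_{L^2(dr)}\lesssim S$. Therefore

$$\int|\mathcal T||\phi|^{3/2}dx\lesssim\int_0^\infty q\,(r\Phi)^{1/2}(r|\phi|)^{3/2}dr\lesssim S\,\|q\|_{L^2(dr)}\|r\phi\|_{L^2(dr)}\lesssim S^3. \tag{7.1}$$

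*Step 3: the Poisson equation.* Let $\mathfrak n(s)=\int m(|v|^2/2-s)\,dv$. Then $\mathfrak n(0)=1$, and

$$\mathfrak n'(s)=2\pi\sqrt2\int_0^\infty m(e-s)\,e^{-1/2}de$$

is continuous and positive. The Poisson equation reads

$$-\Delta\phi+1-\mathfrak n(-\phi)=\sigma,\qquad\sigma(x)=\int_{\mathcal T(x)}\big(F-m(H)\big)\,dv .$$

Put $\kappa(x)=\int(F-m(H))^2dv$. The difference $m(H)-\mu$ has constant sign in $v$ and is $O(|\phi|)$. So (2.1) gives

$$\kappa\lesssim\eta+|\phi|\,|\mathfrak n(-\phi)-1|\lesssim\eta+\phi^2,\qquad\text{and hence}\qquad\int\kappa\,dx\lesssim\varepsilon .$$

We have $|\sigma|\lesssim|\mathcal T|$ and $\sigma^2\le|\mathcal T|\kappa$. Multiplying these gives $|\sigma|\lesssim\kappa^{1/3}|\mathcal T|^{2/3}$.

We may test the equation with $\phi$, because $\rho\in L^2+L^{5/3}\subset H^{-1}$. Using $\phi\,(1-\mathfrak n(-\phi))\gtrsim\phi^2$, Hölder's inequality and (7.1), we get

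$$S^2\lesssim\int|\sigma\phi|\,dx\lesssim\Big(\int\kappa\Big)^{1/3}\Big(\int|\mathcal T||\phi|^{3/2}\Big)^{2/3}\lesssim\varepsilon^{1/3}S^2 .$$

For small $\varepsilon$ this forces $S=0$. ∎

## 8. Proofs of the theorems

To obtain uniform convergence of $E$, we must rule out concentration at the origin.

**Lemma 9.** If $F\in\mathcal S(A,M)$ satisfies (D), then $|\mathcal E(s,r)|\le Cr^{1/2}$ for all $s\ge0$ and $r\le1$. Here $C$ also depends on $g_0$.

*Proof.* Let $R_0$ be large and $R\ge R_0$. Put

$$B_R=\{z:\ |X(s)|\le r,\ \ R\le|V(s)|\le2R,\ \ |V(0)|<R/4\}.$$

Let $z\in B_R$ and $(x,v)=Z(s,z)$. Follow the particle backward for a time at most $4/R$. While its impulse is at most $R/8$, the coordinate $\xi=X\cdot v/|v|$ is bounded and moves monotonically with speed at least $R/2$. Since $|E|\lesssim|\xi|^{-4/5}$, the impulse is $O(1/R)$. For $R_0$ large, this bound therefore holds on the whole interval.

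In particular, $B_R$ is empty if $s\le4/R$. Otherwise, at time $s'=s-4/R$,

$$X(s')=x-4v/R+O(R^{-2}),\qquad V(s')=v+O(R^{-1}).$$

So $(s',z)$ is incoming, and $Z(s',z)\in\Gamma(1,R',4r)$ for some $R'\in\{R/2,R,2R\}$. Moreover $K(s',z)\ge|V(s')|-|V(0)|\ge R'/8$. By (3.3), $|B_R|\lesssim r^2R^{-3}$. Volume preservation also gives $|B_R|\lesssim r^3R^3$.

Consider a particle in $\{|x|\le r\}$ at time $s$ with $|v|\ge R_0$. If it belongs to no $B_R$ with $R=2^iR_0$, then it carries the value $F\le g_0(|v|/8)$. Thus

$$\int_{|x|\le r}\int F(s)\,dv\,dx\le Cr^3+C\sum_{R=2^iR_0}\min(r^3R^3,r^2R^{-3})\le Cr^{5/2}.$$

The formula for $\mathcal E$ gives the claim. ∎

**Proof of Theorem 2.** The sequence $(F,t_n)$ is quiet. Apply the compactness of §2 and Propositions 6 and 7. Under (D), Lemma 9 upgrades uniform convergence on the sets $\{r\ge r_0\}$ to uniform convergence on $\mathbb R^3$. Interpolation with the $L^2$ bound gives all $p>2$. ∎

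**Proof of Theorem 1.** Take $\varepsilon$ from Proposition 8. By Propositions 6–8, every limiting field of a quiet sequence in $\mathcal S(A,\varepsilon)$ is zero. This proves (a). Together with Lemma 9, it proves the decay of $E$ in (d).

When $\phi_*=0$, we have $U=\{x\cdot v\ne0\}$, whose complement is null. So Proposition 7 and the bound $F\le A$ give $F(t)\to\mu$ in $L^1_{\rm loc}(\mathbb R^6)$. With the tail bound (2.2), this proves (b).

Suppose (c) fails for some $\delta$. Then there are $F_n\in\mathcal S(A,\varepsilon)$ for which the set in (c) has measure greater than $2n$. By Lemma 4, the function

$$\mathcal D_n(t)=\sum_{N\ge1}\frac{2^{-N}}{2NC_N}\int_{t-N}^{t+N}d_N^{F_n}(s)\,ds$$

has integral at most $1$. So that set contains a time $t_n\ge n$ with $\mathcal D_n(t_n)\le1/n$. The sequence $(F_n,t_n)$ is quiet, so its fields at the times $t_n$ tend to zero in $L^3$. This is a contradiction.

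It remains to prove the convergence of velocities in (d). If $\int_0^\infty|E(t,X(t,z))|\,dt<\infty$, then $V(t,z)$ converges. Let $B$ be a bounded set of labels on which this integral is infinite. We show that $V(s,\cdot)\to0$ in measure on $B$.

Fix $c>0$. For large $s$, no pair $(s,z)$ with $z\in B$ and $|V(s,z)|\ge c$ is free. Indeed, an outgoing pair has $K=\infty$, and a free incoming pair would have $|X(0,z)|\ge cs/2$ by (3.1). Summing (3.3) over $R=2^ic$, with $\Lambda=C_B/R$, gives

$$|\{z\in B:\ |V(s)|\ge c,\ |X(s)|\ge a\}|\le C_{B,c}\,a^{-1/2}.$$

Now suppose $|V(s)|\ge2c$ and $|X(s)|\le a$. Since $\|E(t)\|_\infty\to0$, for large $s$ this particle has $|V|\ge c$ and $|X|\ge a$ at time $s+2a/c$. Therefore

$$\limsup_{s\to\infty}|\{z\in B:|V(s)|\ge2c\}|\le2C_{B,c}\,a^{-1/2}.$$

Let $a\to\infty$. ∎

## 9. Existence: proof of Proposition 0

Choose radial functions $p_i\in C_c^\infty(\mathbb R^3)$ whose span is dense in the radial test functions and whose gradients are orthonormal in $L^2$. For $k\in\mathbb N$, we solve the Vlasov equation with datum $F_0$ and field

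$$E^k=-\sum_{i\le k}c_i(t)\nabla p_i,\qquad c_i(t)=\int p_i\,\rho^k(t)\,dx . \tag{9.1}$$

First regard $c=(c_i)$ as a given continuous function. The flow $Z^c$ is then classical and preserves spherical symmetry. Since $\partial_e\mathfrak h=f-m(e)$, along trajectories we have

$$\tfrac d{dt}\mathfrak h=(F-\mu)\,E^k\cdot V,\qquad\big|\tfrac d{dt}\mathfrak h\big|\le|E^k|\big(\mathfrak h+\omega(V)\big).$$

By Gronwall's lemma, $\iint\mathfrak h$ stays locally bounded, and $\frac d{dt}\iint\mathfrak h=\int E^k\cdot j$. The continuity equation holds as in §2, so $\int p_i\rho\,dx$ is locally Lipschitz in $t$.

Condition (9.1) is the fixed point equation

$$c_i(t)=\int F_0(z)\,p_i(X^c(t,z))\,dz-\int p_i\,dx .$$

Consider it on the ball $\{|c-c(0)|\le1\}$ of $C([0,\tau])$, with $\tau\le1$. The Lipschitz bound shows that this ball is preserved for small $\tau$. Only labels $z=(x,v)$ with $|x+tv|\le C$ contribute to the integral, and by (2.2) they carry bounded mass. Also $|X^c-X^{c'}|\le C\tau^2\|c-c'\|_\infty$. So the map is a contraction for a time $\tau$ depending only on $k,m,A$ and on bounds for $|c(0)|$ and the initial value of $\iint\mathfrak h$.

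For the fixed point, $\dot c_i=\int\nabla p_i\cdot j$. Hence $\iint\mathfrak h+\frac12\sum c_i^2$ is conserved. By Bessel's inequality it is at most $\mathcal H(F_0)\le M$. The approximate solution $F^k$ is therefore global.

Along a subsequence, $F^k(t)\rightharpoonup F(t)$ weakly-$*$, locally uniformly in $t$. By (2.2), $\rho^k(t)\to\rho(t)$ in distributions. Therefore $E^k(t)\rightharpoonup E(t)$ in $L^2$, where $E$ is radial and $\operatorname{div}E=\rho$.

We now use the averaging lemma of [DL2]. It states that if $F^k$ and $G^k$ are bounded in $L^2_{\rm loc}$ and $(\partial_t+v\cdot\nabla_x)F^k=\operatorname{div}_vG^k$, then $\int F^k\zeta(v)\,dv$ is relatively compact in $L^2_{\rm loc}$ for each $\zeta\in C_c^\infty$. Applied with $G^k=-E^kF^k$, it shows that $E^kF^k\to EF$ in distributions. So $F$ solves (1.1). Lower semicontinuity gives $\mathcal H(F(t))\le M$ for every $t$. ∎
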